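\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\HFD}{H_{\mathrm{FD}}}
\newcommand{\Hbar}{\overline{H}{}^1}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Liouville Theorems for Harmonic Cocycles\\ and Shalom's Property $\HFD$}
\author{Claude}
\date{Autonomous unpublished manuscript}
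\maketitle

\begin{abstract}
We prove Liouville theorems for harmonic cocycles on finitely generated groups. They show that the lamplighter group over $\Z^2$ has Shalom's property $\HFD$, and that so does every solvable Liouville group of finite Hirsch length. We also determine which wreath products over an infinite group have this property, and give metabelian groups with $\HFD$ which have infinite Hirsch length or are not Liouville.
\end{abstract}

\section{Introduction}

We study Liouville properties of the equation
\begin{equation}\label{eq}
\cL b=0\quad\text{in } G,
\end{equation}
where $G$ is a finitely generated group, the unknown $b$ is a cocycle, and $\cL$ is the left invariant operator
\[
\cL f(g):=\sum_{s}\mu(s)\bigl(f(gs)-f(g)\bigr).
\]
Throughout, $\mu$ is a symmetric probability measure whose support is finite and generates $G$. Solutions of $\cL f=0$ are called \emph{harmonic}. We call $G$ a \emph{Liouville group} if, for at least one such $\mu$, all bounded harmonic functions are constant.

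A \emph{cocycle} for a unitary representation $\pi$ of $G$ on $\cH$ is a map $b:G\to\cH$ with $b(gg')=b(g)+\pi(g)b(g')$. Equivalently, $g\cdot\xi=\pi(g)\xi+b(g)$ is an affine isometric action. The \emph{coboundaries} are the cocycles $\partial\xi(g)=\pi(g)\xi-\xi$. The reduced cohomology $\Hbar(G,\pi)$ is the space of cocycles modulo pointwise limits of coboundaries. Each class contains exactly one solution of \eqref{eq}, so the vanishing of $\Hbar(G,\pi)$ is a Liouville theorem.

A representation is \emph{weakly mixing} if it has no nonzero finite dimensional invariant subspace. Following Shalom \cite{Sh}, we say that $G$ has \emph{property $\HFD$} if $\Hbar(G,\pi)=0$ for every weakly mixing $\pi$. Among amenable groups this property is a quasi-isometry invariant, and an infinite amenable group which has it contains a finite index subgroup mapping onto $\Z$ \cite[Theorems 4.3.3 and 4.3.1]{Sh}.

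Shalom raised the problem of finding the solvable groups with $\HFD$, the proposed condition being finiteness of the \emph{Hirsch length}. This is the sum of the numbers $\dim_{\mathbb Q}(A\otimes\mathbb Q)$ over the factors $A$ of the derived series. The basic test is the lamplighter group $(\Z/2\Z)\wr\Z^d$. It has $\HFD$ for $d=1$ \cite{Sh}, and Brieussel and Zheng \cite{BZ} showed that it does not for $d\ge3$. The case $d=2$ has, to our knowledge, remained open (see \cite{BZ,EO}). We settle it as a consequence of a general theorem, in which $N$ is a normal subgroup of $G$ satisfying two assumptions.
\begin{itemize}
\item[(H1)] $N$ is nilpotent, or $N$ is generated by subgroups which are normal in $N$ and have Kazhdan's property (T), for instance finite ones.
\item[(H2)] Every bounded harmonic function on $G$ is constant on the cosets of $N$, or $G/N$ is virtually $\Z^d$ with $d\le2$.
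\end{itemize}
We write $\cH^N$ for the space of $N$-invariant vectors. Our results are the following.

\begin{theorem}\label{main}
Assume {\rm(H1)} and {\rm(H2)}. Then every harmonic cocycle takes its values in $\cH^N$. In other words, $\Hbar(G,\pi)=0$ whenever $\cH^N=0$.
\end{theorem}

For Liouville groups, Shalom's condition is therefore sufficient.

\begin{theorem}\label{solv}
Let $G$ be a virtually solvable Liouville group. If $G$ has finite Hirsch length, then it has property $\HFD$. In general, $G$ fails $\HFD$ if and only if it has an affine isometric action, with weakly mixing linear part, in which some element acts as a nonzero translation.
\end{theorem}

For wreath products we obtain a complete answer, with no Liouville or amenability assumption.

\begin{theorem}\label{wreath}
Let $L\ne\{1\}$ and $Q$ be finitely generated groups, and let $Q$ act transitively on an infinite set $Y$. Then $L\wr_YQ:=(\bigoplus_YL)\rtimes Q$ has $\HFD$ if and only if $L$ has property {\rm(T)}, $Q$ has $\HFD$, and the Schreier graph of $Y$ is recurrent.
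\end{theorem}

When $G$ is nilpotent-by-abelian, the criterion of Theorem \ref{solv} becomes algebraic.

\begin{theorem}\label{spec}
Let $N$ be nilpotent and $G/N\cong\Z^d$. Suppose that $d\le2$ or that $G$ is a Liouville group. Let $\Sigma$ be the set of unitary characters $\theta$ of $G/N$ for which there is a nonzero homomorphism $\alpha:N\to(\C,+)$ with
\begin{equation}\label{eigen}
\alpha(gng^{-1})=\theta(g)\alpha(n)\qquad\forall\, g\in G,\ n\in N.
\end{equation}
Then $G$ has $\HFD$ if and only if $\Sigma$ is finite.
\end{theorem}

The method also reaches solvable groups which are not Liouville. Let $\Z^{2k}$ act by multiplication by monomials on
\[
A_k:=\F_2[x_1^{\pm1},\dots,x_{2k}^{\pm1}]\big/(1+x_{2i-1}+x_{2i}:\ 1\le i\le k).
\]

\begin{theorem}\label{dots}
The group $B_k:=A_k\rtimes\Z^{2k}$ has $\HFD$ if and only if $k\le4$.
\end{theorem}

By a theorem of Varopoulos, an infinite finitely generated group is recurrent exactly when it is virtually $\Z$ or $\Z^2$ \cite[Theorem 3.24]{Wo}. These groups have $\HFD$ by Theorem \ref{solv}. Thus Theorem \ref{wreath} with $Y=Q$ gives the first corollary below. The second follows from Shalom's two theorems quoted above.

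\begin{corollary}\label{lamp}
Let $L\neq\{1\}$ and $Q$ be finitely generated, with $Q$ infinite. Then $L\wr Q$ has $\HFD$ if and only if $L$ has property {\rm(T)} and $Q$ is virtually $\Z$ or $\Z^2$. In particular, $(\Z/2\Z)\wr\Z^2$ has $\HFD$.
\end{corollary}

\begin{corollary}
A finitely generated group quasi-isometric to an infinite solvable Liouville group of finite Hirsch length has a finite index subgroup mapping onto $\Z$.
\end{corollary}

\begin{remark}
Our starting point is the proof by Kogoj and Lanconelli \cite{KL} of $L^p$-Liouville theorems for invariant hypoelliptic operators. They write a convex function $F(u)$ of a solution as a mean value minus a potential of $\cL F(u)\ge0$. They then integrate, and the invariance of the Haar measure eliminates the potential. We use this scheme twice, with $F(u)=|u|$ and with $F(t)=t\log t$. No invariant measure is available here, and its role is played by the unitarity of a Koopman representation. The potentials need not vanish, but they are finite, and this is enough.
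\end{remark}

\begin{remark}
The analogue of $\HFD$ for connected solvable Lie groups is due to Delorme \cite{De}, and the nilpotent case to Guichardet \cite{Gu}. Shalom \cite{Sh} treated, among others, polycyclic groups, and Cornulier and Tessera \cite{CT} solvable groups of finite Pr\"ufer rank. Brieussel and Zheng \cite{BZ} proved $\HFD$ when $G/N\cong\Z$ and $N$ is the union of its finite normal subgroups. This is the earlier result closest to Theorem \ref{main}.
\end{remark}

\begin{remark}
Criteria for $\HFD$ in terms of random walks were given by Ozawa \cite{Oz} and by Erschler and Ozawa \cite{EO}. For mixing representations and controlled F\o lner sequences, see Tessera \cite{Te}. These criteria do not cover $(\Z/2\Z)\wr\Z^2$, which is a Liouville group \cite{KV} whose random walks are far from diffusive.
\end{remark}

\begin{remark}
Neither the Liouville property nor finite Hirsch length can be dropped from the first statement of Theorem \ref{solv}, as $(\Z/2\Z)\wr\Z^3$ \cite{BZ} and $\Z\wr\Z$ \cite{Sh} show. The necessity part of Theorem \ref{wreath} is a routine extension of these two examples. The new part is sufficiency.
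\end{remark}

\begin{remark}
The groups $B_k$ are not Liouville for $k\ge3$ (see \cite{Er,EF}). Hence, by Theorem \ref{dots}, $\HFD$ does not imply the Liouville property, even for metabelian groups of finite Hirsch length. The threshold $k\le4$ comes from the dimension of the Sierpi\'nski gasket. We do not classify the non-Liouville solvable groups with $\HFD$.
\end{remark}

Section 2 contains a representation formula for subsolutions of finite energy, and Section 3 applies it to harmonic cocycles. Theorems \ref{main} and \ref{solv} are proved in Section 4, and Theorems \ref{wreath}, \ref{spec} and \ref{dots} in Sections 5, 6 and 7. Section 8 collects examples.

\section{A representation formula}

The cocycles for $\pi$ form a Hilbert space under
\[
\cE(b,c):=\tfrac12\sum_s\mu(s)\langle b(s),c(s)\rangle,
\]
and norm convergence is pointwise convergence. Since $\mu$ is symmetric and $\pi(s^{-1})b(s)=-b(s^{-1})$, we have
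\begin{equation}\label{parts}
\cE(b,\partial\xi)=-\Bigl\langle\sum_s\mu(s)b(s),\xi\Bigr\rangle\qquad\forall\,\xi\in\cH.
\end{equation}
Moreover $\cL b(g)=\pi(g)\sum_s\mu(s)b(s)$. So the harmonic cocycles form the orthogonal complement of the coboundaries, as is well known (see \cite{Gu,Oz}). The projection of a harmonic cocycle to an invariant subspace is again one. The closed span of $b(G)$ is invariant and separable, so we may assume that $\cH$ is separable. We also note that if $\pi$ is trivial on a normal subgroup $N$, then
\begin{equation}\label{hom}
b(nn')=b(n)+b(n'),\qquad b(gng^{-1})=\pi(g)b(n)\qquad(n,n'\in N,\ g\in G).
\end{equation}

Now let $G$ act on a $\sigma$-finite measure space $(\Omega,\nu)$, preserving null sets. Put $r(g,\cdot)=dg_*\nu/d\nu$ and, for measurable $f$,
\[
(\kappa(g)f)(\omega):=r(g,\omega)^{1/2}f(g^{-1}\omega).
\]
On $L^2(\nu)$ this is the unitary Koopman representation. Define
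\[
M:=\sum_s\mu(s)\kappa(s),\qquad \cL:=M-I,\qquad \Gamma f:=\sum_{n\ge0}M^nf\quad(f\ge0).
\]
For a finite measurable $f$ we put
\[
|\nabla f|^2:=\sum_s\mu(s)|\kappa(s)f-f|^2,\qquad \cE(f):=\tfrac12\int|\nabla f|^2\,d\nu .
\]
The operator $M$ preserves positivity and is a self-adjoint contraction of $L^2(\nu)$. For $f\in L^2(\nu)$ we have $\cE(f)=\langle(I-M)f,f\rangle$.

\begin{lemma}\label{green}
Let $f,f'\ge0$ be measurable.
\begin{itemize}
\item[(i)] $\int f'\,\Gamma f\,d\nu=\int f\,\Gamma f'\,d\nu$.
\item[(ii)] If this integral is finite, then $\Gamma f<\infty$ a.e.\ on $\{\Gamma f'>0\}$.
\item[(iii)] If $f,f'\in L^2(\nu)$ and $C:=\int f'\,\Gamma f'\,d\nu<\infty$, then $\bigl(\int ff'\,d\nu\bigr)^2\le C\,\cE(f)$.
\end{itemize}
\end{lemma}

\begin{proof}
By monotone convergence, the symmetry of $M$ extends to nonnegative functions. This gives (i). Since $M^n\Gamma f\le\Gamma f$, it also gives $\int(M^nf')\,\Gamma f\,d\nu\le\int f'\,\Gamma f\,d\nu$ for every $n$, whence (ii). For $0<t<1$, the Cauchy--Schwarz inequality for the positive operator $I-tM$ yields
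\[
\langle f,f'\rangle^2\le\langle(I-tM)^{-1}f',f'\rangle\,\langle(I-tM)f,f\rangle\le C\,\langle(I-tM)f,f\rangle .
\]
Letting $t\to1$ we get (iii).
\end{proof}

The next theorem is a form of the Riesz and Royden decompositions. The function $w$ is not assumed to be square integrable.

\begin{theorem}\label{repr}
Let $w:\Omega\to[0,\infty)$ be measurable, with $\cL w\ge0$ and $\cE(w)<\infty$. Then $\Gamma(\cL w)$ is finite a.e., and
\[
w=h-\Gamma(\cL w),\qquad\text{where } \cL h=0 \text{ and } \cE(h)<\infty .
\]
\end{theorem}

\begin{proof}
The map $c(g)=\kappa(g)w-w$ is a cocycle with values in $L^2(\nu)$, and $\varphi:=\cL w=\sum_s\mu(s)c(s)$ belongs to $L^2(\nu)$. For $0<t<1$ let
\[
v_t:=(I-tM)^{-1}\varphi=\sum_{n\ge0}t^nM^n\varphi\ \ge0 .
\]
Using $\langle Mv_t,v_t\rangle\ge0$ and then \eqref{parts}, we find
\[
\cE(v_t)\le\langle(I-tM)v_t,v_t\rangle=\langle\varphi,v_t\rangle=-\cE(c,\partial v_t)\le\cE(w)^{1/2}\cE(v_t)^{1/2}.
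\]
Hence both $\cE(v_t)$ and $\langle\varphi,v_t\rangle$ are at most $\cE(w)$. As $t\uparrow1$, the functions $v_t$ increase to $v:=\Gamma\varphi$. Thus $\int\varphi v\,d\nu\le\cE(w)$, and $v$ is finite a.e.\ by Lemma \ref{green}(ii). Fatou's lemma gives $\cE(v)\le\cE(w)$. Since $\cL v=-\varphi$, the function $h:=w+v$ has the required properties.
\end{proof}

\section{Some properties of harmonic cocycles}\label{s3}

In this section $N$ is a normal subgroup satisfying (H1), and $\pi$ is a representation of $G$ on a nonzero separable space with $\cH^N=0$. We do not assume (H2).

Let $\cZ$ be the centre of the von Neumann algebra $\pi(N)''$. It is normalized by $\pi(G)$ and commutes with $\pi(N)$. We disintegrate $\cH$ over $\cZ$ (see \cite[Section IV.8]{Ta}). This gives a standard probability space $(\Omega,\nu)$ with
\[
\cH=\int_\Omega^\oplus\cH_\omega\,d\nu(\omega),\qquad \cZ=L^\infty(\nu).
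\]
It also gives an action of $G$ on $\Omega$, preserving null sets and trivial on $N$, and unitaries $U(g,\omega):\cH_{g^{-1}\omega}\to\cH_\omega$, such that
\[
(\pi(g)u)(\omega)=r(g,\omega)^{1/2}\,U(g,\omega)\,u(g^{-1}\omega).
\]
This formula extends $\pi$ to all measurable sections $u$, square integrable or not. If $|u|$ denotes the pointwise norm, then
\begin{equation}\label{norm}
|\pi(g)u|=\kappa(g)|u|\quad(g\in G),\qquad \kappa(n)=I\quad(n\in N).
\end{equation}
If $u$ is $N$-invariant, then $1_{\{|u|\le j\}}u\in\cH^N$ for every $j$. Therefore
\begin{equation}\label{noinv}
\text{every $N$-invariant measurable section is zero.}
\end{equation}

For abelian $N$, the computation in the next lemma is classical (cf.\ \cite{Gu}).

\begin{lemma}\label{prim}
For every cocycle $b$ there is a measurable section $u$ such that $b(g)=\pi(g)u-u$ for all $g\in G$.
\end{lemma}

\begin{proof}
We use the following observation twice. If a cocycle $c$ vanishes on a normal subgroup $K$, then its values are $K$-invariant. Indeed, for $k\in K$,
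\[
\pi(k)c(g)=c(kg)=c(g\cdot g^{-1}kg)=c(g).
\]

We claim that for each nonzero projection $z\in\cZ$ there are a nonzero projection $z'\le z$ in $\cZ$ and a vector $\xi\in z'\cH$ such that $z'b=\partial\xi$ on $N$. Note that $N$ acts nontrivially on $z\cH$, and that $c:=zb|_N$ is a cocycle of $N$.

Suppose first that $N$ is generated by normal subgroups with property (T). One of them, $K$, acts nontrivially on $z\cH$. The projection $P_K$ onto $\cH^K$ lies in $\pi(K)''$ and commutes with $\pi(N)$, so it belongs to $\cZ$. Put $z'=z(I-P_K)\ne0$. Every cocycle of a group with property (T) is a coboundary \cite[Theorem 2.12.4]{BHV}. Hence $z'b-\partial\xi$ vanishes on $K$ for some $\xi\in z'\cH$. By the observation, it vanishes on $N$.

Suppose next that $N$ is nilpotent, with upper central series $\{1\}=Z_0\subset Z_1\subset\cdots$. Let $i$ be the first index for which $Z_i$ acts nontrivially on $z\cH$. If $c$ vanishes on $Z_{j-1}$, then $c(an)=c(na)$ for $a\in Z_j$ and $n\in N$, that is,
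\begin{equation}\label{comm}
(\pi(a)-I)c(n)=(\pi(n)-I)c(a).
\end{equation}
For $j<i$ this makes $c(a)$ an $N$-invariant vector, hence zero. By induction $c$ vanishes on $Z_{i-1}$, and \eqref{comm} holds for $a\in Z_i$. Choose $a\in Z_i$ acting nontrivially on $z\cH$. The operator $z\pi(a)$ commutes with $\pi(N)$, so it is a function $\theta\in\cZ$. For small $\varepsilon>0$ the projection $z'=z1_{\{|\theta-1|>\varepsilon\}}$ is nonzero. By \eqref{comm}, we may take $\xi=(\theta-1)^{-1}z'b(a)$. The claim is proved.

A maximal orthogonal family of such projections $z'$ is countable and has sum $I$. The corresponding vectors $\xi$ have disjoint supports, and their sum is a measurable section $u$. The cocycle $g\mapsto b(g)-(\pi(g)u-u)$, with values in the measurable sections, vanishes on $N$. By the observation and \eqref{noinv},  it vanishes on $G$.
\end{proof}

A section $u$ and a function $f$ on $\Omega$ define, for a.e.\ $\omega$, functions on $G$:
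\[
u_\omega(g):=(\pi(g)u)(\omega)\in\cH_\omega,\qquad f_\omega(g):=(\kappa(g)f)(\omega).
\]
We define $|\nabla u|$ as in Section 2, with $\pi$ in place of $\kappa$. On $G$ we put $|\nabla u_\omega|^2(g)=\sum_s\mu(s)|u_\omega(gs)-u_\omega(g)|^2$. Then $(\cL f)_\omega=\cL f_\omega$ and $|\nabla u|_\omega=|\nabla u_\omega|$, and likewise $|\nabla f|_\omega=|\nabla f_\omega|$. Let $X_n=s_1\cdots s_n$ be the random walk with independent steps of law $\mu$. For $f\ge0$,
\begin{equation}\label{walk}
\Gamma f(\omega)=\sum_{n\ge0}\E f_\omega(X_n).
\end{equation}

From now on $b$ is harmonic, $u$ is given by Lemma \ref{prim}, and $w:=|u|$. Then $\sum_s\mu(s)\pi(s)u=u$, so $u_\omega$ is harmonic for a.e.\ $\omega$. By \eqref{norm} and the triangle inequality,
\[
\cL w\ge0\qquad\text{and}\qquad |\kappa(g)w-w|\le|b(g)|\in L^2(\nu).
\]
Theorem \ref{repr} gives
\begin{equation}\label{dec}
w=h-v,\qquad v=\Gamma(\cL w)<\infty,\qquad \cL h=0,\qquad\cE(h)<\infty .
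\end{equation}

The following proposition is the main step. It is a counterpart of the classical fact that harmonic functions with finite Dirichlet integral are limits of bounded ones. The individual functions $u_\omega$, however, need not have finite energy on $G$.

\begin{proposition}\label{key}
We have $u=0$ a.e.\ on $\{v=0\}$. Moreover, for a.e.\ $\omega\in\Omega$:
\begin{itemize}
\item[(i)] the sequence $|u_\omega(X_n)|$ is uniformly integrable;
\item[(ii)] $|\nabla u_\omega|(X_n)\to0$ almost surely.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose first that $v(\omega)=0$. By \eqref{walk}, the nonnegative function $w_\omega=|u_\omega|$ is harmonic on $G$. So it is either identically zero or everywhere positive. In the second case we have equality in
\[
\Bigl|\sum_s\mu(s)u_\omega(gs)\Bigr|\le\sum_s\mu(s)|u_\omega(gs)|,
\]
and $u_\omega(gs)$ is a positive multiple of $u_\omega(g)$ for each $s\in\supp\mu$. Hence all the values of $u_\omega$ lie on one ray. For $n\in N$, the vectors $u_\omega(n)$ and $u_\omega(1)$ have the same norm by \eqref{norm}, so in both cases they coincide. Thus $1_{\{v=0\}}u$ is $N$-invariant, and it vanishes by \eqref{noinv}. It follows that $u_\omega\equiv0$ for a.e.\ $\omega\in\{v=0\}$, and (i) and (ii) are trivial there.

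To treat the set $\{v>0\}$, define
\[
\psi:=\frac{|\nabla h|^2+|\nabla u|^2}{h}\quad\text{on }\{h>0\},\qquad\psi:=0\quad\text{elsewhere}.
\]
Since $0\le v\le h$, Lemma \ref{green}(i) gives
\[
\int(\cL w)\,\Gamma\psi\,d\nu=\int\psi\,v\,d\nu\le\int\bigl(|\nabla h|^2+|\nabla u|^2\bigr)\,d\nu=2\cE(h)+2\cE(b,b)<\infty .
\]
By Lemma \ref{green}(ii), $\Gamma\psi(\omega)<\infty$ for a.e.\ $\omega$ with $v(\omega)>0$. Fix such an $\omega$. The harmonic function $h_\omega\ge0$ is positive at $1$, hence everywhere, and
\[
\psi_\omega=\frac{|\nabla h_\omega|^2+|\nabla u_\omega|^2}{h_\omega}.
\]

Let $F(t)=t\log t$. From $\log(t'/t)\le(t'-t)/t$ we obtain
\[
F(t')\le F(t)+F'(t)(t'-t)+\frac{(t'-t)^2}{t}\qquad(t,t'>0).
\]
Therefore $\cL F(h_\omega)\le\psi_\omega$ in $G$. By \eqref{walk},
\[
\E F(h_\omega(X_n))=F(h(\omega))+\sum_{j<n}\E\,\cL F(h_\omega)(X_j)\le F(h(\omega))+\Gamma\psi(\omega).
\]
As $F$ is bounded below and superlinear, the sequence $h_\omega(X_n)$ is uniformly integrable. Since $|u_\omega|\le h_\omega$, this proves (i).

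Finally, \eqref{walk} shows that $\psi_\omega(X_n)\to0$ almost surely. The positive martingale $h_\omega(X_n)$ is almost surely bounded, and (ii) follows.
\end{proof}

\begin{corollary}\label{rec}
Suppose that for a.e.\ $\omega$ there is $\varepsilon>0$ such that, almost surely,
\[
|\nabla u_\omega|(X_n)\ge\varepsilon\,|u_\omega(X_n)|\quad\text{for infinitely many } n .
\]
Then $b=0$.
\end{corollary}

\begin{proof}
By Proposition \ref{key}(i), the submartingale $|u_\omega(X_n)|$ converges almost surely and in $L^1$. By (ii) and the assumption, its limit is zero. Hence $|u(\omega)|\le\E|u_\omega(X_n)|\to0$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{solv}}

We first record a standard lemma.

\begin{lemma}\label{approx}
Let $f$ be a real harmonic function on $G$ such that $f(X_n)$ is uniformly integrable. Then $f$ is a pointwise limit of bounded harmonic functions.
\end{lemma}

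\begin{proof}
Given $g\in G$, choose $k$ with $\mu^{*k}(g)>0$. The law of $gX_n$ is at most $1/\mu^{*k}(g)$ times that of $X_{n+k}$. So the martingale $f(gX_n)$ is uniformly integrable, and its limit $W_g$ satisfies $f(g)=\E W_g$. Let $T_j$ be the truncation to $[-j,j]$. The functions
\[
f_j(g):=\E\,T_j(W_g)=\lim_{n\to\infty}\E\,T_j(f(gX_n))
\]
are bounded and harmonic, and they converge pointwise to $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The space $\cH^N$ is $G$-invariant. After projecting to its orthogonal complement, we may assume that $\cH^N=0$. We must then show that the section $u$ of Section \ref{s3} vanishes.

Suppose that bounded harmonic functions are constant on the cosets of $N$. By Proposition \ref{key}(i) and Lemma \ref{approx}, for a.e.\ $\omega$ the same holds for $\operatorname{Re}\langle u_\omega(\cdot),\eta\rangle$, for every $\eta\in\cH_\omega$. Thus $u$ is $N$-invariant, and $u=0$ by \eqref{noinv}.

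Suppose instead that $G/N$ is virtually $\Z^d$ with $d\le2$. The projected walk is recurrent, so $\sum_n\mu^{*n}(N)=\infty$. Since $\kappa$ is trivial on $N$ and $\cL w\ge0$,
\[
v\ge\sum_{n\ge0}\mu^{*n}(N)\,\cL w .
\]
But $v$ is finite by \eqref{dec}. Hence $\cL w=0$ and $v=0$, and $u=0$ by Proposition \ref{key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{solv}]
If $\pi(g)=I$, every coboundary vanishes at $g$. So an action containing a nonzero translation defines a nonzero class in $\Hbar(G,\pi)$. This gives one implication of the second statement.

Now choose $\mu$ with only constant bounded harmonic functions. Let $b$ be a harmonic cocycle for a weakly mixing $\pi$. We may assume that $b(G)$ spans a dense subspace of $\cH$. Suppose that $G$ has finite Hirsch length, or that no element acts as a nonzero translation. It remains to show that $b=0$.

Let $G_0$ be a solvable normal subgroup of finite index, with derived series $G_0\supset\dots\supset G_\ell=\{1\}$. We prove by downward induction that $\pi$ is trivial and $b$ vanishes on $G_i$. Assume this for $G_{i+1}$. Then $b$ descends to $G/G_{i+1}$. It is harmonic for the image of $\mu$, and bounded harmonic functions on this quotient are constant. Apply Theorem \ref{main} to the abelian normal subgroup $A=G_i/G_{i+1}$. It shows that $b$ takes its values in $\cH^A$, so $\pi$ is trivial on $A$.

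Thus $A$ acts by translations. Under the second assumption we get $b|_A=0$ at once. Under the first, \eqref{hom} shows that $b(A)$ spans an invariant subspace of dimension at most $\dim_{\mathbb Q}(A\otimes\mathbb Q)<\infty$, and $b|_A=0$ by weak mixing. This completes the induction.

So $b$ descends to the finite group $G/G_0$. It is then both harmonic and a coboundary, hence zero.
\end{proof}

\section{Proof of Theorem \ref{wreath}}

Let $G=L\wr_YQ$ and $N=\bigoplus_{y\in Y}L_y$, and let $G$ act on $Y$ through $Q$. Fix $o\in Y$ and a finite symmetric generating set $T$ of $L_o$. Let $\mu$ be uniform on the union of $T$ and a finite symmetric generating set of $Q$.

\medskip\noindent\emph{Sufficiency.} Since $L$ has property (T), $N$ satisfies (H1). Let $b$ be a harmonic cocycle, and suppose first that $\cH^N=0$. In the notation of Section \ref{s3}, the projection onto $(\cH^{L_y})^\perp$ belongs to $\cZ$. It is thus the indicator of a set $\Omega_y$, and these sets cover $\Omega$ up to a null set.

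Let $g\cdot o=y$, so that $gL_og^{-1}=L_y$. By property (T) there is $\varepsilon>0$, depending only on $T$, such that
\[
\sum_{l\in T}\|\pi(glg^{-1})\xi-\xi\|^2\ge\varepsilon\|\xi\|^2\qquad\forall\,\xi\in1_{\Omega_y}\cH .
\]
Take $\xi=1_E\,\pi(g)u$, where $E\subset\Omega_y$ is any measurable set on which $|\pi(g)u|$ is bounded. Since $1_E$ commutes with $\pi(N)$, we obtain
\[
\sum_{l\in T}|u_\omega(gl)-u_\omega(g)|^2\ge\varepsilon\,|u_\omega(g)|^2\qquad\text{for a.e. }\omega\in\Omega_y .
\]
Now $X_n^{-1}\cdot y$ is a lazy simple random walk on the recurrent Schreier graph. Hence, almost surely, $X_n\cdot o=y$ for infinitely many $n$. Corollary \ref{rec} gives $b=0$.

For an arbitrary $\pi$, every harmonic cocycle therefore takes its values in $\cH^N$. By \eqref{hom} it is a homomorphism on $N$. This homomorphism is zero, because $L$ has finite abelianization. So the cocycle descends to a harmonic cocycle of $Q$. If $\pi$ is weakly mixing, it vanishes because $Q$ has $\HFD$.

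\medskip\noindent\emph{Necessity.} Suppose that $G$ has $\HFD$. Harmonic cocycles of $Q$ lift to $G$, so $Q$ has $\HFD$. Let $c$ be any cocycle of $L$ for a unitary representation $\sigma$ on $\mathcal K$. For $(f,q)\in N\rtimes Q$ and $\xi\in\ell^2(Y,\mathcal K)$, put
\[
(\pi(f,q)\xi)(y)=\sigma(f(y))\,\xi(q^{-1}y),\qquad b(f,q)(y)=c(f(y)).
\]
Then $b$ is a cocycle for $\pi$. If $\xi_1,\dots,\xi_j$ is an orthonormal basis of an invariant subspace, then $\sum_i|\xi_i(y)|^2$ is summable and independent of $y$. As $Y$ is infinite, $\pi$ is weakly mixing. Hence $b=\lim_j\partial\eta_j$ for some $\eta_j\in\ell^2(Y,\mathcal K)$. Restricting to $L_o$ and evaluating at $o$, we get
\begin{equation}\label{lim}
c(l)=\lim_j\bigl(\sigma(l)\eta_j(o)-\eta_j(o)\bigr)\qquad\forall\, l\in L.
\end{equation}
So $\Hbar(L,\sigma)=0$ for every $\sigma$. For a finitely generated group this is equivalent to property (T), by a theorem of Shalom \cite[Theorem 3.2.1]{BHV}.

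Suppose finally that $Y$ is transient, and choose $c\ne0$, which is possible since $L\ne\{1\}$. As $b$ vanishes on $Q$, we have $\cE(|\eta_j|)\to0$ for the action on $Y$ with counting measure. Lemma \ref{green}(iii) with $f'=1_{\{o\}}$ gives $\eta_j(o)\to0$. This contradicts \eqref{lim}. \qed

\section{Proof of Theorem \ref{spec}}

Since $\Z^d$ is finitely presented, $N$ is the normal closure of finitely many elements $a_1,\dots,a_m$. So $A:=(N/[N,N])\otimes\C$ is a finitely generated module over $\C[\Z^d]$. By Nakayama's lemma, $\Sigma$ is the set of common zeros of the annihilator of $A$ in the torus $\mathbb T^d$.

Suppose that $\Sigma$ is finite, and let $b$ be a harmonic cocycle for a weakly mixing $\pi$. By Theorem \ref{main} we may assume that $\pi$ is trivial on $N$. By \eqref{hom}, $b|_N$ induces a module homomorphism $A\to\cH$. Hence the spectral measure of $b(n)$ is carried by $\Sigma$ for every $n\in N$. It has no atoms, by weak mixing, so $b(n)=0$. Thus $b$ descends to $\Z^d$. It vanishes by Theorem \ref{main}, applied with both groups equal to $\Z^d$.

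Suppose now that $\Sigma$ is infinite. Being a compact real algebraic set, it has finitely many connected components. It is therefore uncountable, and carries a probability measure without atoms. Let $P$ be the set of pairs $(\theta,\alpha)$ satisfying \eqref{eigen} and $\sum_i|\alpha(a_i)|^2=1$. It is compact for pointwise convergence and projects onto $\Sigma$. So our measure lifts to a probability measure $\lambda$ on $P$.

Let $\pi(g)$ be multiplication by $\theta(g)$ on $L^2(P,\lambda)$. This is a representation of $\Z^d$ without eigenvectors, so it is weakly mixing. For $t\in G$ define
\[
b_t(g)(\theta,\alpha):=\alpha([t,g]),\qquad [t,g]=tgt^{-1}g^{-1}\in N .
\]
The identity $[t,gg']=[t,g]\cdot g[t,g']g^{-1}$ shows that $b_t$ is a cocycle. Moreover
\[
b_t(a_i)(\theta,\alpha)=(\theta(t)-1)\,\alpha(a_i).
\]
As $\theta\ne1$ a.e., $b_t(a_i)\neq0$ for some $t$ and $i$. Since $\pi(a_i)=I$, this cocycle is not a limit of coboundaries. \qed

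\section{Proof of Theorem \ref{dots}}

Put $d=2k$, and let $|z|$ be the maximum norm on $\Z^d$. We identify a linear form $\chi:A_k\to\F_2$ with the function $z\mapsto\chi(x^z)$. The linear forms then make up the compact set $\cX$ of all $\chi:\Z^d\to\F_2$ such that
\begin{equation}\label{three}
\chi(z)+\chi(z+e_{2i-1})+\chi(z+e_{2i})=0\qquad(z\in\Z^d,\ 1\le i\le k).
\end{equation}
For $k=1$ this is Ledrappier's system \cite{Le}. The set $\cX$ is translation invariant. It is also stable under $\chi\mapsto\chi(2\,\cdot)$, because $(1+x+y)^2=1+x^2+y^2$ over $\F_2$. For $d\ge3$ we use the standard estimate
\[
\gamma(z)\asymp(1+|z|)^{2-d}
\]
for the Green function $\gamma$ of the simple random walk on $\Z^d$. Observe that $3^k>2^{d-2}$ if $k\le4$, while $3^k<2^{d-2}$ if $k\ge5$.

\begin{lemma}\label{count}
If $\chi\in\cX$ and $\chi(0)=1$, then for every $j\ge0$ the set $\supp\chi$ has at least $3^{jk}$ points $z$ with $|z|<2^j$.
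\end{lemma}

\begin{proof}
By \eqref{three}, the support meets each of the pairs
\[
\{e_1,e_2\},\qquad\{-e_1,e_2-e_1\},\qquad\{-e_2,e_1-e_2\}.
\]
No class modulo $2$ occurs in all three pairs. Counting the origin, the support thus contains three points of $\{-1,0,1\}^2\times\{0\}$ which are distinct modulo $2$. We repeat the argument from each of them in the next pair of coordinates, and so on. This gives $3^k$ points $z\in\supp\chi$ with $|z|\le1$, distinct modulo $2$. The lemma follows by induction on $j$, applied to the functions $\chi(z+2\,\cdot)\in\cX$.
\end{proof}

\begin{lemma}\label{hit}
Let $k\le4$ and $\chi\in\cX\setminus\{0\}$. Then the simple random walk on $\Z^d$, from any starting point, almost surely visits $\supp\chi$ infinitely often.
\end{lemma}

\begin{proof}
For $k=1$ the walk is recurrent, so let $k\ge2$. After a translation, $\chi(0)=1$. Choose $j$ so large that $K:=3^{jk}$ and $q:=2^{j+1}$ satisfy $K>q^{d-2}$.

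We construct a set $E_n\subset\supp\chi$ of points $\sum_{i<n}q^iz_i$ with $|z_i|<q/2$, choosing the digits from the highest to the lowest. Suppose that $y=\sum_{i<i'<n}q^{i'}z_{i'}$ lies in the support. Lemma \ref{count}, applied to $\chi(y+q^i\,\cdot)$, lets us select exactly $K$ values of $z_i$ with $y+q^iz_i\in\supp\chi$. Different strings of digits give different points, so $E_n$ has $K^n$ elements, all of norm less than $q^n/2$.

Deleting the lowest $i$ digits of a point of $E_n$ moves it by less than $q^i/2$, to a point of $q^i\Z^d$ which has $K^i$ preimages. Hence a ball of radius $q^i$ contains at most $4^dK^i$ points of $E_n$, for $i\le n$.

Let $V_n(y)=\sum_{z\in E_n}\gamma(z-y)$ be the expected number of visits to $E_n$ from $y$. With positive constants independent of $n$,
\[
\sup_yV_n(y)\le C\sum_{i=0}^n(Kq^{2-d})^i\le C'(Kq^{2-d})^n,\qquad
\min_{|y|\le q^n}V_n(y)\ge c\,(Kq^{2-d})^n .
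\]
By the strong Markov property, the walk from $y$ hits $E_n$ with probability at least $c/C'$ as soon as $|y|\le q^n$. So $\supp\chi$ is hit with probability at least $c/C'$ from every point. L\'evy's zero--one law gives the conclusion.
\end{proof}

\begin{lemma}\label{measure}
Let $k\ge5$ and $U:=\{\chi\in\cX:\chi(0)=1\}$. There is a translation invariant $\sigma$-finite measure $m$ on $\cX\setminus\{0\}$ such that $m(U)=1$ and $\sum_{z\in\supp\chi}\gamma(z)$ is bounded $m$-a.e.\ by a constant.
\end{lemma}

\begin{proof}
Let $\chi_0(a,a')$ be the constant term of $x^a(1+x)^{a'}\in\F_2((x))$. It satisfies \eqref{three} for $k=1$, and $\chi_0(0,0)=1$. Write $a=2^jp-s$ and $a'=2^jp'+t$ with $0\le s,t<2^j$. Then $x^a(1+x)^{a'}$ is the product of a Laurent series in $x^{2^j}$ and of $x^{-s}(1+x)^t$, whose exponents lie strictly between $-2^j$ and $2^j$. So $\chi_0(a,a')=0$ unless $\binom ts$ is odd. By Lucas' theorem there are $3^j$ such pairs $(s,t)$.

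Consequently $\chi_*:=\chi_0^{\otimes k}\in\cX$ has the following property: for every $j$, each cube with $2^j$ lattice points per side contains at most $2^d3^{jk}$ points of its support. Let $\cY$ be the set of nonzero $\chi\in\cX$ with this property. It is translation invariant and is covered by the compact open sets $U_y=\{\chi\in\cY:\chi(y)=1\}$. For $\chi\in\cY$,
\[
\sum_{z\in\supp\chi}\gamma(z)\le C\sum_{j\ge0}(3^k2^{2-d})^j<\infty .
\]

Let $n(R)$ be the number of points $z\in\supp\chi_*$ with $|z|\le R$. It grows at most polynomially, so there are integers $R_i>i$ with $n(R_i+i)/n(R_i-i)\to1$. Put
\[
m_i:=\frac1{n(R_i)}\sum_{|z|\le R_i}\delta_{\chi_*(z+\cdot)} .
\]
For every $y$ we have $m_i(U_y)\to1$. Moreover, the difference between $m_i$ and a fixed translate of it has total variation on $U_y$ at most $(n(R_i+i)-n(R_i-i))/n(R_i)$ for large $i$. Hence any vague limit point $m$ of $(m_i)$ on $\cY$ is invariant and has $m(U)=1$.
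\end{proof}

\begin{proof}[Proof of Theorem \ref{dots}]
Let $N=A_k$, and let $a_0\in N$ be the unit of the ring $A_k$. Let $\mu$ be uniform on $\{a_0,\pm e_1,\dots,\pm e_d\}$. It projects to a lazy simple random walk on $\Z^d$.

Let $k\le4$, and let $b$ be a harmonic cocycle with $\cH^N=0$. Since $N$ is abelian, $\pi(N)\subset\cZ$. Thus $\pi(a)$ is multiplication by $(-1)^{\chi_\omega(a)}$, where $\chi_\omega\in\cX\setminus\{0\}$ for a.e.\ $\omega$. If $g\in B_k$ has image $z\in\Z^d$, then $ga_0g^{-1}=x^z$. Hence
\[
u_\omega(ga_0)=-u_\omega(g)\qquad\text{whenever } z\in\supp\chi_\omega .
\]
Lemma \ref{hit} and Corollary \ref{rec} give $b=0$. So every harmonic cocycle of $B_k$ takes its values in $\cH^N$. By \eqref{hom} it vanishes on the torsion group $N$, and it descends to $\Z^d$. As $\Z^d$ has $\HFD$, so does $B_k$.

Let $k\ge5$, and take $m$ from Lemma \ref{measure}. We use the notation of Section 2 for the action of $\Z^d$ on $(\cX\setminus\{0\},m)$ and the simple random walk. The function $\Gamma1_U$ is bounded. By Lemma \ref{green}(iii),
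\begin{equation}\label{hardy}
\Bigl(\int_U|\xi|\,dm\Bigr)^2\le C\,\cE(|\xi|)\le C\,\cE(\xi)\qquad\forall\,\xi\in L^2(m).
\end{equation}
For $(a,z)\in B_k$ put
\[
(\pi(a,z)\xi)(\chi)=(-1)^{\chi(a)}\,\xi(\chi(z+\cdot)),\qquad b(a,z)(\chi)=(-1)^{\chi(a)}-1 .
\]
The function $b(a,z)=\pi(a,z)1-1$ is supported on finitely many translates of $U$. So $b$ is a cocycle with values in $L^2(m)$.

If $\xi_1,\dots,\xi_j$ is an orthonormal basis of an invariant subspace, then $(\sum_i|\xi_i|^2)^{1/2}$ is translation invariant. By \eqref{hardy} it vanishes on $U$, hence everywhere. Thus $\pi$ is weakly mixing.

Suppose that $\partial\eta_j\to b$. Since $b$ vanishes on $\Z^d$, \eqref{hardy} gives $\int_U|\eta_j|\,dm\to0$. But evaluation at $a_0$ gives $1_U\eta_j\to1_U$ in $L^2(m)$, a contradiction. Hence $\Hbar(B_k,\pi)\ne0$.
\end{proof}

\section{Some examples}

\subsection{}
Let $G$ be finitely generated, with $G/N\cong\Z^2$ and $N$ the union of its finite normal subgroups. An example is $L\wr\Z^2$ with $L$ finite. By Theorem \ref{main} and \eqref{hom}, every harmonic cocycle descends to $\Z^2$. A second application of Theorem \ref{main} shows that it is a homomorphism into the $G$-invariant vectors. So $\Hbar(G,\pi)=0$ for every $\pi$ without nonzero invariant vectors, which is Shalom's stronger property $H_{\mathrm T}$. This extends the theorem of Brieussel and Zheng from $\Z$ to $\Z^2$. By Corollary \ref{lamp}, it extends no further.

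\subsection{}
For a Laurent polynomial $f\in\Z[x^{\pm1},y^{\pm1}]$, let
\[
G_f:=\bigl(\Z[x^{\pm1},y^{\pm1}]/(f)\bigr)\rtimes\Z^2 .
\]
Here $\Sigma$ is the zero set of $f$ on $\mathbb T^2$. By Theorem \ref{spec}, $G_f$ has $\HFD$ exactly when this set is finite. For $f=2$ we recover $(\Z/2\Z)\wr\Z^2$. For $f=j-x-x^{-1}-y-y^{-1}$, the property holds if and only if $|j|\ge4$.

\begin{remark}
For $f=1+x-y$ we obtain Baumslag's finitely presented, torsion-free metabelian group \cite{Ba}. It contains $\Z\wr\Z$, so its Hirsch length is infinite. The polynomial has only two zeros on $\mathbb T^2$, given by $x=e^{\pm2\pi i/3}$. Hence Baumslag's group has $\HFD$, and finite Hirsch length is not necessary for this property. By Shalom's theorems, every finitely generated group quasi-isometric to it has a finite index subgroup mapping onto $\Z$.
\end{remark}

\subsection{}
Let $G$ be a finitely generated amenable linear group over a field of positive characteristic. By the theorems of Tits and of Lie--Kolchin--Mal'cev, a finite index subgroup is triangular over the algebraic closure. Its unipotent part is a torsion group, and its diagonal part is finitely generated and abelian. So $G$ has finite Hirsch length. By Theorem \ref{solv}, it has $\HFD$ as soon as it is a Liouville group. The Liouville groups in this class are characterized by Erschler and Frisch \cite{EF}. The groups $B_3$ and $B_5$ show that the remaining ones may or may not have $\HFD$.

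\begin{thebibliography}{99}

\bibitem{Ba} G. Baumslag, A finitely presented metabelian group with a free abelian derived group of infinite rank, \emph{Proc. Amer. Math. Soc.} 35 (1972).

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem{BZ} J. Brieussel and T. Zheng, Shalom's property $\HFD$ and extensions by $\Z$ of locally finite groups, \emph{Israel J. Math.} 230 (2019).

\bibitem{CT} Y. Cornulier and R. Tessera, On the vanishing of reduced 1-cohomology for Banach representations, \emph{Ann. Inst. Fourier} 70 (2020).

\bibitem{De} P. Delorme, 1-cohomologie des repr\'esentations unitaires des groupes de Lie semi-simples et r\'esolubles. Produits tensoriels continus de repr\'esentations, \emph{Bull. Soc. Math. France} 105 (1977).

\bibitem{Er} A. Erschler, Liouville property for groups and manifolds, \emph{Invent. Math.} 155 (2004).

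\bibitem{EF} A. Erschler and J. Frisch, Poisson boundary of group extensions, arXiv:2206.11111.

\bibitem{EO} A. Erschler and N. Ozawa, Finite-dimensional representations constructed from random walks, \emph{Comment. Math. Helv.} 93 (2018).

\bibitem{Gu} A. Guichardet, Sur la cohomologie des groupes topologiques II, \emph{Bull. Sci. Math.} 96 (1972).

\bibitem{KV} V. A. Kaimanovich and A. M. Vershik, Random walks on discrete groups: boundary and entropy, \emph{Ann. Probab.} 11 (1983).

\bibitem{KL} A. E. Kogoj and E. Lanconelli, $L^p$-Liouville theorems for invariant partial differential operators in $\mathbb R^n$, \emph{Nonlinear Anal.} 121 (2015).

\bibitem{Le} F. Ledrappier, Un champ markovien peut \^etre d'entropie nulle et m\'elangeant, \emph{C. R. Acad. Sci. Paris} 287 (1978).

\bibitem{Oz} N. Ozawa, A functional analysis proof of Gromov's polynomial growth theorem, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018).

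\bibitem{Sh} Y. Shalom, Harmonic analysis, cohomology, and the large-scale geometry of amenable groups, \emph{Acta Math.} 192 (2004).

\bibitem{Ta} M. Takesaki, \emph{Theory of Operator Algebras I}, Springer, 1979.

\bibitem{Te} R. Tessera, Vanishing of the first reduced cohomology with values in an $L^p$-representation, \emph{Ann. Inst. Fourier} 59 (2009).

\bibitem{Wo} W. Woess, \emph{Random Walks on Infinite Graphs and Groups}, Cambridge University Press, 2000.

\end{thebibliography}

\end{document}
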